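# Dynamic programming needs its table: the slice-wise polynomial space conjecture for monotone computation

Claude

*Autonomous unpublished manuscript*

## Abstract

XNLP- and XALP-hardness are taken as evidence that dynamic programming on graph decompositions needs large tables. This rests on the Slice-wise Polynomial Space Conjecture of Pilipczuk and Wrochna. We prove its monotone analogue unconditionally and determine the time–space trade-off.

Our hard problem is Binary CSP on the $k\times n$ grid with $m$ colours, which Bodlaender and Szilágyi proved XNLP-complete. The textbook algorithm stores $O(m^k)$ values. We show that every monotone program with $m^{k-\varepsilon}$ registers needs superpolynomial time, even if registers hold arbitrary reals. With $m^s$ registers, $0<s<k$, and $\omega(1)\le n\le m^{o(1)}$, the optimal time is $m^{(k-s\pm o(1))\log_2 n}$.

For every fixed constraint graph, the optimal time exponent in small space is its treedepth. We also prove exponential time–space trade-offs for monotone circuits, resolution and cutting planes that hold for any fixed polynomial amount of space.

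## 1. Introduction

Pilipczuk and Wrochna [PW], following Allender et al. [A+], asked whether the tables of dynamic programming can be avoided. Their conjecture, in the form used in [BGNS, BS], says that no XNLP-hard problem can be solved in time $N^{f(k)}$ and space $f(k)N^{O(1)}$ simultaneously. Here $N$ is the input length and $k$ is the parameter. The conjecture is what turns completeness theorems such as those of Bodlaender and Szilágyi [BS] into statements about memory.

The unrestricted conjecture implies $\mathsf{NL}\not\subseteq\mathsf{SC}$ [PW], and we do not prove it. We prove its analogue for a model that contains pure dynamic programming with arbitrary recomputation.

### The model

A **monotone program** of length $T$ with $S$ registers is a sequence of $T$ instructions. Each instruction writes one of the following into a register:

- an input variable or a real constant;
- $\varphi(r,r')$, where $r,r'$ are previously written registers and $\varphi:\mathbb R^2\to\mathbb R$ is any function nondecreasing in both arguments.

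The output is the last value written. This is Pudlák's monotone real circuit model [Pud] with a space bound. It includes $(\vee,\wedge)$ programs, $(\max,+)$ programs, and $(+,\times)$ programs over the nonnegative reals. Programs are nonuniform, and inputs may be reread freely.

Let $G=(V,E)$ be a connected graph with at least two vertices. Let $Q$ consist of the singletons $\{v\}$ and the edges $\{u,v\}$. A Binary CSP instance on $G$ with $m\ge2$ colours has a bit $p_{c,a}$ for each $c\in Q$ and $a\in[m]^c$, saying whether $a$ is allowed on $c$. Define

$$\mathrm{CSP}_{G,m}(p)=\bigvee_{x\in[m]^V}\ \bigwedge_{c\in Q}p_{c,\,x|_c}.$$

On the grid with $k$ rows and $n$ columns, this problem is XNLP-complete with parameter $k$ [BS, Theorem 1]. The textbook algorithm is a monotone program of length $O(knm^{k+1})$ with $O(m^k)$ registers.

Throughout, $\log$ has base 2.

### Results

**Theorem 1 (grids).** Let $G$ be the $k\times n$ grid, with $k\ge1$ and $n\ge 8k$. Put $\Gamma=(16kn)^4\log^2m$.

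(a) Every monotone program for $\mathrm{CSP}_{G,m}$ with $S$ registers has length
$$T\ \ge\ \left(\frac{m^k}{S\,\Gamma^k}\right)^{\lfloor\log(n/(4k))\rfloor}.$$

(b) For every integer $1\le B\le m^k$, there is a $(\vee,\wedge)$ program with $O((m^k/B)\log n)$ registers and length $O(knm^{2k}B^{\log n})$.

Fix $0<s<k$, and let $n\to\infty$ with $n=m^{o(1)}$. The two bounds show that the optimal length with $m^s$ registers is $m^{(k-s\pm o(1))\log n}$.

**Corollary 2 (the conjecture for monotone programs).** Fix $k$ and $0<\varepsilon\le k$. On the $k\times m$ grid with $m$ colours, every monotone program with at most $m^{k-\varepsilon}$ registers has length at least
$$m^{(\varepsilon^2/(16k)-o(1))\log m}.$$
Hence no monotone programs solve Binary CSP on grids with length $N^{f(k)}$ and $f(k)N^{O(1)}$ registers, for any function $f$.

Grids with $k$ rows have pathwidth, treewidth and outerplanarity at most $k$. So the corollary covers all three parameters of [BS].

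**Corollary 3 (independent set).** For all $\varepsilon,c>0$ there is $\delta>0$ such that the following holds for infinitely many $w$. Some graph $H$ has pathwidth at most $w$ and at most $2^w$ vertices, and every $(\max,+)$ program for Maximum Weight Independent Set on $H$ with at most $2^{(1-\varepsilon)w}|V(H)|^c$ registers has length at least $2^{\delta w^2}$.

The inputs here are the vertex weights. Lokshtanov, Mnich and Saurabh observed that polynomial space can be achieved in time $2^{O(w^2)}$ times a polynomial, and asked about doing better ([LMS]; see [PW]). Pure dynamic programming cannot do better.

**Corollary 4 (connectivity).** Every monotone program for directed or undirected $s$–$t$ connectivity on $N$ vertices with $S\le N$ registers has length $2^{\Omega(\log^2(N/S))}$.

Polynomial length therefore requires $N/2^{O(\sqrt{\log N})}$ registers. This matches the space used by the algorithm of Barnes, Buss, Ruzzo and Schieber [BBRS].

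Call a $(\vee,\wedge)$ circuit *skew* if every $\wedge$-gate has an input variable as an argument. Skew circuits correspond to monotone nondeterministic branching programs. They are the monotone counterpart of the stack-free nondeterministic computation behind XNLP.

**Theorem 5 (every graph).** Fix $G$. Up to factors polylogarithmic in $m$:

(a) the optimal length of a monotone program for $\mathrm{CSP}_{G,m}$ with polylogarithmically many registers is $m^{\mathrm{td}(G)}$;

(b) the optimal size of a skew circuit for $\mathrm{CSP}_{G,m}$ is $m^{\mathrm{pw}(G)+1}$.

Moreover, on complete binary trees with $\Theta(m^{1/6})$ vertices, $\mathrm{CSP}_{G,m}$ has polynomial-size monotone circuits, but skew circuits need size $m^{\Omega(\log m)}$.

Here td is treedepth and pw is pathwidth. The last statement is a monotone analogue of $\mathsf{XNLP}\ne\mathsf{XALP}$.

Without a width restriction, the loss from limited space can be exponential. The *space* of a refutation is the maximum number of lines held in memory, with axioms reloadable at any time.

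**Theorem 6 (exponential trade-offs).** For every constant $c\ge1$, there are infinite families of:

(a) functions on $N$ bits with polynomial-size monotone circuits, for which every monotone program with $N^c$ registers has length at least $2^{N^{1/200}}$;

(b) CNF formulas of size $N$ with polynomial-size resolution refutations, for which every resolution or cutting planes refutation in space $N^c$ has length at least $2^{N^{1/200}}$.

The degrees of the polynomials depend on $c$. Cutting planes may use arbitrary coefficients and any sound rule with two premises.

### Previous work

**Dynamic programming.** Chen, Reidl, Rossmanith and Sánchez Villaamil [CRRS] proved space lower bounds for algorithms that pass over the decomposition once. That model excludes recomputation. Korhonen [Kor] and Kluk and Nederlof [KN] proved size lower bounds for tropical circuits. Komarath, Pandey and Rahul [KPR] obtained the exponents $\mathrm{tw}+1$, $\mathrm{pw}+1$ and $\mathrm{td}$ for monotone *arithmetic* circuits, branching programs and formulas. These three papers give no time–space trade-offs. Arithmetic lower bounds also do not imply bounds for the decision problem.

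**Monotone space.** Strong lower bounds on monotone depth and space are known [KW, GS, RM, Pot], as are trade-offs for cutting planes in sublinear space [GP, RNV]. For Boolean gates and small $S$, bounds like Corollary 4 can be extracted from [KW, GS]; the point of that corollary is the full range of $S$. A similar trade-off is known for the NNJAG model of graph automata [EPA].

The conjecture allows memory much larger than the input. Communication arguments that pay for transmitting the memory give nothing in that range. The recent supercritical trade-offs for monotone circuits [GMRS, R+] concern depth rather than space. To our knowledge, no superpolynomial time–space trade-off with superlinear space was known for monotone circuits or for cutting planes.

**Resolution.** Beame, Beck and Impagliazzo [BBI] and Beck, Nordström and Tang [BNT] proved trade-offs with superlinear space. In their results, restricting space raises the length from $T_0$ to $T_0^{\Omega(\log\log N/\log\log\log N)}$. These are the strongest such results we know. Theorem 6 raises the length from polynomial to exponential.

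### Method and credit

The main new tool is the pivot lemma of Section 3. For a random planted solution, each intermediate value is sensitive to some CSP variables. The lemma says that any $r$ prescribed sensitivities, at distinct variables, hold simultaneously with probability about $m^{-r}$. This remains true when they belong to different intermediate values.

We then do a binary search over time. It finds many sensitivities among only $S(\lceil\log T\rceil+1)$ stored values, and a union bound finishes the proof.

Our hard inputs come from the lifting framework of [RM, GP], and our "lines" are the triangles of [GGKS]. The spreadness argument follows [Ros, L+]. Binary search over time is Savitch's idea, used for proofs in [PR]. Union bounds over tuples of stored lines appear in [BBI]. The gadget of Section 6 is inspired by private circuits [ISW].

## 2. One framework for programs and proofs

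A **template** $\Psi$ is an unsatisfiable constraint system. It consists of:

- a set $V$ of $\nu\ge2$ *sites*;
- for each site $v$, a label set $\Sigma_v=\mathbb F_2^{d_v}$ of size at most $\sigma$, where $\sigma\ge2$;
- a set $Q$ of constraints, each a predicate on the labels of a set of sites called its *scope*.

A *labelling* is an element of $\prod_v\Sigma_v$. A *pointer* is an element $x\in[m]^V$. A *table* $y$ assigns a label $y_{v,a}\in\Sigma_v$ to every $(v,a)\in V\times[m]$. Write $y[x]$ for the labelling $(y_{v,x_v})_{v\in V}$.

Introduce a bit $p_{c,a}$ for each constraint $c$ and each assignment $a$ of colours in $[m]$ to its scope. Define two kinds of inputs.

- In $P_x$, the bit $p_{c,a}$ is 1 exactly when $a$ agrees with $x$.
- In $N_y$, the bit $p_{c,a}$ is 1 exactly when the labels $y_{v,a_v}$ satisfy $c$.

We also define a CNF formula $\Phi(\Psi,m)$. Its variables are $X_{v,a}$, for $(v,a)\in V\times[m]$, and the bits of a table $y$. For each site $v$ it has the clause $\bigvee_aX_{v,a}$. For each $c$, each $a$, and each labelling $z$ of the scope that violates $c$, it has the clause forbidding
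$$\bigwedge_{v\in\mathrm{scope}(c)}\big(X_{v,a_v}\wedge\ y_{v,a_v}=z_v\big).$$

A **line** $g$ is a pair of real functions, $g^+$ on pointers and $g^-$ on tables. Put
$$D_g=\{(x,y):g^-(y)<g^+(x)\}.$$

A **derivation** of length $T$ and space $S$ is a sequence $M_0=\emptyset,M_1,\dots,M_T$ of sets of at most $S$ lines. We require $M_t\subseteq M_{t-1}\cup\{g_t\}$, where $g_t$ is one of the following.

- An *axiom* for some $c\in Q$: the labelling $y[x]$ violates $c$ for all $(x,y)\in D_{g_t}$.
- An *inference* from some $g',g''\in M_{t-1}$: we have $D_{g_t}\subseteq D_{g'}\cup D_{g''}$.

Finally, $M_T$ must contain a *final* line $g$, for which $D_g$ contains all pairs.

**Lemma 7.** Each of the following gives a derivation of length $T$ and space $S$:

1. a monotone program of length $T$ with $S$ registers that outputs 1 on every $P_x$ and 0 on every $N_y$;
2. a resolution or cutting planes refutation of $\Phi(\Psi,m)$ of length $T$ and space $S$.

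*Proof.* Let $M_t$ correspond to the memory just after step $t$.

For a value $g$ computed by a program, put $g^+(x)=g(P_x)$ and $g^-(y)=g(N_y)$. Loading $p_{c,a}$ gives an axiom for $c$. A constant has $D_g=\emptyset$. An operation gives an inference, because $\varphi$ is nondecreasing. The output is final.

In a refutation, write each clause or inequality as $\ell(X)+\ell'(y)\ge d$. Let $X(x)$ be the indicator vector of the pairs $(v,x_v)$. Put $g^+(x)=d-\ell(X(x))$ and $g^-(y)=\ell'(y)$. Then $D_g$ is the set of pairs that falsify the inequality. Initial clauses and Boolean axioms are axioms in our sense. Sound rules give inferences, and the contradiction is final. ∎

**Binary search.** Let $L=\lceil\log T\rceil$, and put $M_t=M_T$ for $T<t\le2^L$. For $\tau\in[2^L]$, repeatedly halve the interval $(0,2^L]$, keeping the half that contains $\tau$. Let $H_\tau$ be the union of $M_{2^L}$ and the sets $M_t$ at the midpoints encountered. Then $|H_\tau|\le(L+1)S$, and there are fewer than $2T$ choices of $\tau$.

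All our lower bounds on derivations are at most $m^\nu$. We may therefore assume $T\le m^\nu$, which gives
$$|H_\tau|\le2\nu S\log m.\tag{1}$$

## 3. The pivot lemma

Given a set $Y$ of tables, define
$$Z_g(x)=\{\,y[x]: y\in Y,\ (x,y)\in D_g\,\}.$$
Two properties follow from the definitions.

- **(Z1)** If $g$ is an axiom for $c$, every labelling in $Z_g(x)$ violates $c$.
- **(Z2)** If $g$ is inferred from $g',g''$, then $Z_g(x)\subseteq Z_{g'}(x)\cup Z_{g''}(x)$.

Let $Z$ be a set of labellings. Call a site $v$ **pivotal for $(g,Z)$ at $x$** if $Z\cap Z_g(x)=\emptyset$, but some member of $Z$ agrees outside $v$ with some member of $Z_g(x)$.

**Lemma 8 (pivot lemma).** Let $\Lambda=32\sigma\nu^2\ln(\sigma m)$. For every derivation of length $T\le m^\nu$, the set $Y$ can be chosen so that the following hold.

- **(Z3)** If $g$ is final, then $Z_g(x)$ contains every labelling, for every $x$.
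- **(Z4)** Let $v_1,\dots,v_r$ be distinct sites, $g_1,\dots,g_r$ any lines of the derivation, and $Z_1,\dots,Z_r$ any sets of labellings. For a uniformly random pointer $x$,
$$\Pr\big[v_i\text{ is pivotal for }(g_i,Z_i)\text{ at }x\text{, for all }i\big]\le(\Lambda/m)^r.$$

We use Janson's inequality [JŁR, Theorem 2.14] in the following form. Keep each element of a finite set independently with probability $q$. For a nonempty family $\mathcal P$ of nonempty subsets, let
$$\mu=\sum_{P\in\mathcal P}q^{|P|},\qquad \Xi=\sum_{P\cap P'\neq\emptyset}q^{|P\cup P'|}.$$
The second sum is over ordered pairs from $\mathcal P$, including $P=P'$. Then the probability that no member of $\mathcal P$ is kept entirely is at most $\exp(-\mu^2/(2\Xi))$.

*Proof of Lemma 8.* Regard a partial pointer $\alpha$ as a set of pairs $(v,a)$, with at most one pair per site. Let $B(\alpha,Z)$ be the set of tables $y$ for which some $z\in Z$ satisfies $y_{v,a}=z_v$ for all $(v,a)\in\alpha$. Give the tables the uniform measure, and put
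$$\eta=(\sigma m)^{-4\nu},\qquad K=4\sigma\nu\ln(1/\eta)=\Lambda/2.$$

**Step 1: choosing $Y$.** A *cell* is a set
$$\{y\in B(\alpha,\{z\}):g^-(y)<\theta\},$$
where $g$ is a line and $\theta$ is a value of $g^+$. Only the labels of $z$ on the sites of $\alpha$ matter. So the number of cells is at most $Tm^\nu(m\sigma+1)^\nu\le(2\sigma m^3)^\nu$.

Start with $Y$ equal to the set of all tables. While some cell meets $Y$ in a nonempty set of measure at most $\eta$, delete that cell from $Y$. Each cell is deleted at most once. The total measure deleted is therefore at most $(2\sigma m^3)^\nu\eta<\sigma^{-\nu}$.

Every event $y[x]=z$ has measure at least $\sigma^{-\nu}$, so it meets $Y$. This proves (Z3).

**Step 2: there are few minimal extensions.** Fix $g$ and $Z$. For a value $\theta$ of $g^+$, let
$$W_\theta(\alpha)=\{y\in Y\cap B(\alpha,Z):g^-(y)<\theta\}.$$
This set can only shrink when $\alpha$ grows or $\theta$ decreases. It is a union of intersections of $Y$ with cells. Hence it is empty or has measure greater than $\eta$.

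For $b\ge1$, let $\mathcal F(\alpha,b)$ consist of the partial pointers $\beta\supseteq\alpha$ with $|\beta|=|\alpha|+b$ for which some value $\theta_\beta$ of $g^+$ satisfies
$$W_{\theta_\beta}(\beta)=\emptyset,\qquad W_{\theta_\beta}(\gamma)\ne\emptyset\ \text{ whenever }\alpha\subseteq\gamma\subsetneq\beta.$$
We claim that
$$|\mathcal F(\alpha,b)|\le K^b.\tag{2}$$

Suppose not. Write $\mathcal F_\gamma$ for the set of members of $\mathcal F(\alpha,b)$ that contain $\gamma$. Choose an inclusion-maximal $\gamma\supseteq\alpha$ with $|\mathcal F_\gamma|>K^d$, where $d=|\alpha|+b-|\gamma|$. Necessarily $d\ge1$.

Let $\mathcal P=\{\beta\setminus\gamma:\beta\in\mathcal F_\gamma\}$. Its members have size $d$. By maximality, any $j\ge1$ given pairs lie together in at most $K^{d-j}$ of them.

Let $\theta$ be the least $\theta_\beta$ over $\beta\in\mathcal F_\gamma$. Then $W_\theta(\gamma)$ is nonempty, so its measure exceeds $\eta$. Also $W_\theta(\beta)=\emptyset$ for every $\beta\in\mathcal F_\gamma$. Therefore
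$$\Pr_y\big[y\in B(\gamma,Z)\text{, and }y\notin B(\beta,Z)\text{ for all }\beta\in\mathcal F_\gamma\big]>\eta.\tag{3}$$

Condition on any values of the entries of $y$ indexed by $\gamma$ that put $y$ in $B(\gamma,Z)$. Fix a witness $z\in Z$. For each site $v$ outside $\gamma$, keep the pair $(v,a)$ if $y_{v,a}=z_v$. Pairs are kept independently, each with probability at least $1/\sigma$. If all of $\beta\setminus\gamma$ is kept, then $y\in B(\beta,Z)$.

Lowering all keeping probabilities to $q=1/\sigma$ can only increase the probability that no member of $\mathcal P$ is kept. Now $\mu=|\mathcal P|\sigma^{-d}$. Using $K^d<|\mathcal P|$, $d\le\nu$ and $K\ge\sigma\nu$, we obtain
$$\Xi\le|\mathcal P|\sum_{j=1}^d\binom djK^{d-j}\sigma^{j-2d}\le\mu^2\big((1+\sigma/K)^d-1\big)\le\frac{2\sigma\nu}{K}\,\mu^2.$$
By Janson's inequality, the probability in (3) is at most $\exp(-K/(4\sigma\nu))=\eta$. This contradiction proves (2).

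**Step 3: the joint bound.** Put $\lambda=\Lambda/m=2K/m$. We may assume $\lambda<1$. Let $\mathcal E$ be the event in (Z4). Let $u(\alpha)$ be the number of sites $v_i$ not assigned by $\alpha$. We prove
$$\Pr[\mathcal E\mid x\supseteq\alpha]\le\lambda^{u(\alpha)}$$
by downward induction on $|\alpha|$. This is trivial if $u(\alpha)=0$.

Otherwise, fix an unassigned $v_i$ and use the notation of Step 2 for $(g_i,Z_i)$. Suppose $x\supseteq\alpha$ satisfies $\mathcal E$, and put $\theta=g_i^+(x)$. Since $v_i$ is pivotal,
$$W_\theta(x)=\emptyset,\qquad W_\theta\big(x\setminus\{(v_i,x_{v_i})\}\big)\ne\emptyset.$$
In particular, $W_\theta(\alpha)\neq\emptyset$. So a minimal $\beta$ with $\alpha\subseteq\beta\subseteq x$ and $W_\theta(\beta)=\emptyset$ belongs to $\mathcal F(\alpha,b)$ for some $b\ge1$.

Every $\beta\in\mathcal F(\alpha,b)$ has $u(\beta)\ge u(\alpha)-b$. By (2) and induction,
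$$\Pr[\mathcal E\mid x\supseteq\alpha]\le\sum_{b\ge1}K^bm^{-b}\lambda^{u(\alpha)-b}=\lambda^{u(\alpha)}\sum_{b\ge1}2^{-b}=\lambda^{u(\alpha)}.$$
Taking $\alpha=\emptyset$ gives (Z4). ∎

From now on, $Y$ is the set supplied by Lemma 8.

## 4. Grids

### 4.1 The parity template

Let $G=(V,E)$ be connected with maximum degree $\Delta$, and fix a root vertex. The sites are the vertices. A label of $v$ has one bit for each edge at $v$, so we can take $\sigma=2^\Delta$. The constraints are those of a Tseitin system.

- The constraint $\{v\}$ says that the bits of $v$ sum to 1 if $v$ is the root, and to 0 otherwise.
- The constraint $\{u,v\}$ says that $u$ and $v$ give the edge $uv$ the same bit.

Adding all these equations gives $0=1$, so the system is unsatisfiable. Hence $\mathrm{CSP}_{G,m}$ rejects every $N_y$. It accepts every $P_x$. By Lemma 7, every program for it gives a derivation.

Call a labelling *$c$-critical* if it violates $c$ and no other constraint. Flipping the bit of $v$ on an edge $e$ changes the status of exactly the two constraints $\{v\}$ and $e$. So if $v\in c\cap c'$, any $c$-critical labelling can be made $c'$-critical by changing only the label of $v$. The zero labelling is critical for the root. By connectivity, $c$-critical labellings exist for every $c$.

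Define
$$A_g(x)=\{c\in Q: Z_g(x)\text{ contains a }c\text{-critical labelling}\}.$$
For $A\subseteq Q$, let $\partial A$ be the set of vertices that lie both in a member of $A$ and in a member of $Q\setminus A$.

**Lemma 9.** Put $\Lambda'=(\Delta+1)\Lambda$.

1. If $g$ is an axiom, then $|A_g(x)|\le1$.
2. If $g$ is inferred from $g',g''$, then $A_g(x)\subseteq A_{g'}(x)\cup A_{g''}(x)$.
3. If $g$ is final, then $A_g(x)=Q$.
4. For distinct vertices $v_1,\dots,v_r$ and any lines $g_1,\dots,g_r$,
$$\Pr_x[v_i\in\partial A_{g_i}(x)\text{ for all }i]\le(\Lambda'/m)^r.$$

*Proof.* Parts 1–3 follow from (Z1)–(Z3).

Suppose $v\in\partial A_g(x)$. Choose $c\notin A_g(x)$ and $c'\in A_g(x)$, both containing $v$. Then $v$ is pivotal for $g$ and the set of all $c$-critical labellings. At most $\Delta+1$ constraints $c$ contain $v$. Part 4 follows from (Z4) and a union bound over these choices. ∎

### 4.2 Proof of Theorem 1(a)

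Put $r=\lfloor\log(n/(4k))\rfloor\ge1$.

**Claim.** For every $x$, there are $\tau$, lines $g_1,\dots,g_r\in H_\tau$, and pairwise disjoint sets $U_i\subseteq\partial A_{g_i}(x)$, each of size $k$.

Fix $x$ and omit it from the notation. A column is *full* for $g$ if all constraints meeting it lie in $A_g$. It is *empty* for $g$ if none do. A column that avoids $\partial A_g$ is full or empty.

Suppose an interval of columns contains fewer than $k$ vertices of $\partial A_g$. Then some row avoids $\partial A_g$ throughout the interval. All constraints meeting that row segment have the same status. Consequently:

$(*)$ In such an interval, the columns that avoid $\partial A_g$ are all full or all empty.

Call $g$ *mostly full* on an interval $R$ of columns if all but at most $2k-2$ columns of $R$ are full. Define *mostly empty* in the same way. Both properties pass to subintervals.

We run a binary search. It maintains a time interval $(t_0,t_1]$ and a column interval $R$ such that:

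- every line of $M_{t_0}$ is mostly empty on $R$;
- some line of $M_{t_1}$ is mostly full on $R$.

Initially the time interval is $(0,2^L]$ and $R$ contains all columns. We stop as soon as $r$ sets have been recorded.

Suppose $t_1-t_0\ge2$, and let $t$ be the midpoint. Let $R^-$ and $R^+$ be the first and the last $\lfloor(|R|-k)/2\rfloor$ columns of $R$. Apply the following rules as long as possible, recomputing $R^\pm$ each time.

- If some $g\in M_t$ has at least $k$ boundary vertices in $R\setminus R^+$, record $g$ and $k$ of them, and replace $R$ by $R^+$.
- If some $g\in M_t$ has at least $k$ boundary vertices in $R\setminus R^-$, record $g$ and $k$ of them, and replace $R$ by $R^-$.

Each recorded set lies in columns that are then discarded, so the recorded sets are disjoint.

A replacement leaves at least $|R|/2-k$ columns, so it at most halves $|R|+2k$. While fewer than $r$ sets have been recorded, we thus have $|R|+2k>n/2^{r-1}\ge8k$. That is, $|R|>6k$.

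Suppose neither rule applies, and let $g\in M_t$. Then $(*)$ applies to both $R\setminus R^+$ and $R\setminus R^-$. These intervals share at least $k$ columns, and one of the shared columns avoids $\partial A_g$. Hence all columns of $R$ that avoid $\partial A_g$ have the same type. At most $2k-2$ columns of $R$ meet $\partial A_g$. So $g$ is mostly full or mostly empty on $R$.

If some line of $M_t$ is mostly full, set $t_1=t$. Otherwise set $t_0=t$. The invariant is preserved.

Suppose we reach $t_1=t_0+1$ before recording $r$ sets. Let $g\in M_{t_1}$ be mostly full. Since $|R|>6k$, it is not mostly empty, so $g\notin M_{t_0}$. It is not an axiom, because a full column accounts for at least two constraints. So it is inferred from two mostly empty lines. The three lines have at most $6k-6$ exceptional columns in total. Some column is therefore full for $g$ and empty for both premises. This contradicts Lemma 9(2).

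The search therefore records $r$ sets. Any $\tau$ in its last time interval satisfies the claim.

Now take a union bound over $\tau$, the $r$ lines and the $kr$ vertices. By (1) and Lemma 9(4), with $\nu=kn$,
$$1\le2T\,(2\nu S\log m)^r\,(\nu\Lambda'/m)^{kr}.$$
Since $\Delta\le4$, we have $\Lambda'\le2560\,\nu^2\ln(16m)\le9000\,\nu^2\log m$. Hence $(4\nu\log m)(\nu\Lambda')\le\Gamma$. It follows that $T\ge(m^k/(S\Gamma^k))^r$. ∎

The proof applies to every derivation. So the same bound holds for resolution and cutting planes refutations of $\Phi(\Psi,m)$, where $\Psi$ is the parity template of the grid.

### 4.3 Proof of Theorem 1(b)

We use the block recursion of [BBRS]. A *state* is a colouring of one column. Define Boolean matrices $C_1,\dots,C_n$ indexed by states. The entry $C_j(a,a')$ says that $a'$ satisfies the constraints inside column $j$ and, if $j>1$, is compatible with the state $a$ in column $j-1$. Each entry is an AND of $O(k)$ inputs. The instance is satisfiable exactly when the Boolean product $C_1\cdots C_n$ is nonzero.

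Partition the states into $B$ blocks of size at most $h=\lceil m^k/B\rceil$. A recursive call receives an interval of matrices, a vector supported on one block, and a target block. It returns the target block of the product of the vector and the matrices.

For a single matrix this takes $O(kh^2)$ instructions. For a longer interval, split it in half. For each of the $B$ intermediate blocks, make one call on each half and OR the result into an accumulator. Each level of recursion needs $O(h)$ registers.

All rows of $C_1$ are equal. So it suffices to start from one unit vector and try all $B$ target blocks. The total length is
$$O\big(kh^2B(2B)^{\lceil\log n\rceil}\big)=O\big(knm^{2k}B^{\log n}\big).\qquad∎$$

### 4.4 The corollaries

*Proof of Corollary 2.* Keep the first $n=\lfloor m^{\varepsilon/(8k)}/(16k)\rfloor$ columns, and set the inputs of all other constraints to 1. Then $\Gamma^k\le m^{\varepsilon/2+o(1)}$, and
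$$\lfloor\log(n/(4k))\rfloor=(\varepsilon/(8k)-o(1))\log m.$$
Theorem 1(a) gives the bound.

The input length is $N=\Theta(km^3)$. For fixed $k>3c+1$ and large $m$, we have $f(k)N^c\le m^{k-1}$. This gives the last assertion. ∎

*Proof of Corollary 3.* Start from the $k\times m$ grid with $m=2^\ell$ colours, viewed as $\ell$-bit strings. Build $H$ as follows.

- For each grid vertex $v$ and each $j\in[\ell]$, create a *bit vertex* $(v,j)$.
- For each input $p_{c,a}$, create a *centre* of weight $p_{c,a}$.
- For $v\in c$ and $j\in[\ell]$, join this centre directly to $(v,j)$ if bit $j$ of $a_v$ is 0. Otherwise join them through a new *middle vertex* of weight 1.
- Give each bit vertex a weight equal to its number of adjacent middle vertices.

A choice of bit vertices encodes a colouring $x$. Given this choice, it is optimal to take every available middle vertex, since centres have weight at most 1. Each middle vertex then contributes exactly 1, either itself or through its bit vertex. The centre of $p_{c,a}$ remains available exactly when $a=x|_c$. So the maximum weight of an independent set is
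$$\#\{\text{middle vertices}\}+\max_x\sum_cp_{c,x|_c}.$$
One threshold instruction turns this value into $\mathrm{CSP}_{G,m}$.

The grid has a path decomposition with bags of size $k+1$. Replace each grid vertex by its bit vertices. Handle each centre in copies of a suitable bag, with one middle vertex at a time. This gives width at most $w=(k+1)\ell+1$. Also $|V(H)|\le m^4$ for large $m$.

Fix $k\ge3$ large enough in terms of $\varepsilon$ and $c$. Then $|V(H)|\le2^w$ and $2^{(1-\varepsilon)w}|V(H)|^c\le m^{k-1}$. Corollary 2 gives length $2^{\Omega_k(\ell^2)}=2^{\Omega_k(w^2)}$. ∎

*Proof of Corollary 4.* Use the parity template of the path on $n$ vertices, rooted at the first vertex. Form a graph with vertices $s$, $t$, $(j,a)^{\rm in}$ and $(j,a)^{\rm out}$, for $j\in[n]$ and $a\in[m]$. Its edges are:

- $s\to(1,a)^{\rm in}$ and $(n,a)^{\rm out}\to t$, always;
- $(j,a)^{\rm in}\to(j,a)^{\rm out}$, if $p_{\{j\},a}=1$;
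- $(j,a)^{\rm out}\to(j+1,b)^{\rm in}$, if $p_{\{j,j+1\},(a,b)}=1$.

On $P_x$ there is a directed $s$–$t$ path. On $N_y$, mark $(j,a)^{\rm in}$ and $(j,a)^{\rm out}$ with the left and right bits of $y_{j,a}$. Mark $s$ and every $(1,a)^{\rm in}$ with 1, and mark $t$ and every $(n,a)^{\rm out}$ with 0. Every edge joins equal marks, so there is not even an undirected $s$–$t$ path. Hence the bound of Section 4.2 applies with $k=1$.

Let $X=N/S$. If $X<\log^9N$, the trivial bound $T=\Omega(N)$ suffices. Otherwise take $n=\lfloor X^{1/10}\rfloor$ and $m=\lfloor(N-2)/(2n)\rfloor$. For large $N$,
$$m/(S\Gamma)=\Omega(X^{1/2}/\log^2N)\ge X^{1/4}.$$
The exponent in the bound is $\Omega(\log X)$, which proves the corollary. ∎

## 5. Every graph: proof of Theorem 5

The upper bounds are standard. Recursion on an optimal elimination tree uses $O_G(m^{\mathrm{td}(G)})$ instructions and $O_G(1)$ registers. Dynamic programming along a path decomposition gives a skew circuit of size $O_G(m^{\mathrm{pw}(G)+1})$. On a tree with $\nu$ vertices, dynamic programming gives a monotone circuit of size $O(\nu m^2)$.

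For the lower bounds we use the parity template of $G$.

### Treedepth

We show that every derivation satisfies
$$2T\ge\left(\frac m{2\nu^2\Lambda'S\log m}\right)^{\mathrm{td}(G)}.\tag{4}$$

Fix $x$. For $R\subseteq V$, let $Q(R)$ be the set of constraints meeting $R$. Run a binary search that maintains a time interval $(t_0,t_1]$, a connected set $R$, and a set $U$ of recorded vertices disjoint from $R$. The invariant is:

- $|U|+\mathrm{td}(G[R])\ge\mathrm{td}(G)$;
- $A_g\cap Q(R)=\emptyset$ for all $g\in M_{t_0}$;
- $A_g\supseteq Q(R)$ for some $g\in M_{t_1}$.

Initially $R=V$ and $U=\emptyset$.

At the midpoint $t$, suppose some $v\in R$ lies in $\partial A_g$ for some $g\in M_t$. Record $v$, and replace $R$ by a component of $G[R]-v$ of maximum treedepth. This lowers the treedepth by at most one. Repeat as long as possible, and stop the whole search if $R$ becomes empty.

If $R$ is still nonempty, connectivity implies that each $A_g$ with $g\in M_t$ either contains or avoids $Q(R)$. So we can halve the time interval and keep the invariant.

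If $R\ne\emptyset$, then $|Q(R)|\ge2$. By Lemma 9(1,2), the invariant is then impossible when $t_1=t_0+1$. Hence $R$ becomes empty. This gives $\mathrm{td}(G)$ distinct vertices, each in the boundary of some line of a single set $H_\tau$. A union bound using (1) and Lemma 9(4) proves (4), and hence part (a).

### Pathwidth

We use the node-search theorem [KP, BRST]. If $w$ cops, placed on and removed from vertices, can catch an invisible and arbitrarily fast robber in $G$, then $w\ge\mathrm{pw}(G)+1$.

Regard a skew circuit with $T$ nodes as a derivation, and fix $x$. Walk backwards from the output. At an $\vee$-gate $g$, move to a child $g'$ with $g'(P_x)=g(P_x)$. Since $g'\le g$ on all inputs, $A_g\subseteq A_{g'}$. At a gate $g'\wedge p$, where $p$ is a variable, move to $g'$.

Read forwards, this walk gives sets $A_0=\emptyset,A_1,\dots,A_j=Q$ with $A_i\subseteq A_{i-1}\cup C_i$. Here $C_i$ is empty or is the set $A_p$ of the input node used at step $i$, so $|C_i|\le1$. Every vertex lies in at least two constraints. Therefore $\partial\{c\}=c$ for each constraint $c$.

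Call a vertex *untouched* by $A$ if it lies in no member of $A$. At step $i$, the cops start on $\partial A_{i-1}$. They then occupy
$$X_i=\partial A_{i-1}\cup\partial C_i\cup\partial A_i,$$
and finally keep only $\partial A_i$.

We claim that a robber who is still free after step $i$ is at a vertex untouched by $A_i$. While the cops hold $\partial A_{i-1}$, he cannot leave the vertices untouched by $A_{i-1}$. Once they hold $X_i$, he also avoids $\partial C_i$, so his vertex is untouched by $A_i$. The cops on $\partial A_i$ then confine him to such vertices.

No vertex is untouched by $Q$, so he is caught. Thus some $X_i$ has at least $\mathrm{pw}(G)+1$ vertices. It lies in the union of the boundaries of one node and its children. A union bound using Lemma 9(4) gives
$$T\ge\left(\frac m{3\nu\Lambda'}\right)^{\mathrm{pw}(G)+1}.$$
This proves part (b).

A complete binary tree has pathwidth $\Theta(\log\nu)$. For $\nu=\Theta(m^{1/6})$, we have $\nu\Lambda'=O(\sqrt m\log m)$. So $T\ge m^{\Omega(\log m)}$. ∎

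## 6. Exponential trade-offs: proof of Theorem 6

The idea is to hide each variable of a hard search problem in secret shares. A line that depends on few sites then reveals nothing. The pivot lemma limits the number of lines that depend on many sites.

### 6.1 The template

Take the pyramid graph with $h+1$ rows and $n=(h+1)(h+2)/2$ vertices. Its *pebbling formula* has a variable $\zeta_i$ for each vertex $i$. For each $i$, one clause says that $\zeta_i$ is true if all its predecessors are true. One more clause says that the top variable is false. Each clause has at most three variables, and each variable occurs in at most three clauses.

The least depth of a decision tree that finds a falsified clause equals the reversible pebbling number of the graph [Cha]. For this pyramid, even the ordinary pebbling number exceeds $h$ [Coo]. So there is an **adversary** that answers any $h$ adaptive queries to the variables without falsifying a clause.

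Fix $k=\lceil10c\rceil$. In this section, implied constants may depend on $k$. The template has two kinds of sites.

**Shares.** Each variable $\zeta_i$ has $4k$ sites, with one-bit labels $s_{i,1},\dots,s_{i,4k}$.

**Monomial sites.** For a clause $C$, take the multilinear polynomial over $\mathbb F_2$ that equals 1 exactly when $C$ is false. Substitute $\zeta_i=\sum_js_{i,j}$ and expand. The result $F_C(s)$ is a sum of between $4k$ and $(4k+1)^3$ distinct monomials, each of degree at most three.

Create a site for each monomial $\mu$ of $F_C$. Its label has one bit $f_{\mu,\mu'}$ for every other monomial $\mu'$ of $F_C$. Impose the constraints
$$f_{\mu,\mu'}=f_{\mu',\mu},\qquad\sum_{\mu'\ne\mu}f_{\mu,\mu'}=\mu(s).\tag{5}$$

These constraints imply $F_C(s)=0$. In other words, the share sums satisfy $C$. So the template is unsatisfiable. It has $\nu=O(n)$ sites and $\sigma=O(1)$, and its scopes have size at most four.

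Put $m=n^{21}$. The number of inputs $p_{c,a}$ and the size of $\Phi(\Psi,m)$ are both $\Theta(nm^4)=\Theta(h^{170})$. Let $N$ be the relevant one of these two quantities. For large $h$, we have $N^c\le m^{k/2}$.

### 6.2 Upper bounds

For a clause $C$, let $V_C$ consist of its monomial sites and the shares of its variables. Then $|V_C|=O(1)$.

Process the pyramid from the bottom. Let $C$ be the clause that derives $\zeta_i$. For each colouring $a$ of the shares of $\zeta_i$, define
$$E_i(a)=\bigvee_{\substack{a'\in[m]^{V_C}\\a'\supseteq a}}\Big(\bigwedge_{e\text{ a constraint (5) of }C}p_{e,a'}\ \wedge\bigwedge_{j\text{ a predecessor of }i}E_j(a')\Big).$$
Each occurrence of $a'$ is restricted to the appropriate sites. Define the output in the same way from the last clause, using $E_{\rm top}$ and placing no condition on $a'$.

This is a monotone circuit of size $nm^{O(1)}$. It accepts every $P_x$. On $N_y$, induction shows that $E_i(a)=1$ implies that the shares selected by $a$ sum to 1. The constraints of the last clause force the top sum to be 0. So the circuit rejects $N_y$. The function it computes is our function for part (a).

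A resolution refutation follows the same induction. For each $i$ and $a$, derive the $O(1)$ clauses expressing
$$\bigwedge_vX_{v,a_v}\ \Longrightarrow\ \sum_vy_{v,a_v}=1\pmod 2,$$
where $v$ ranges over the shares of $\zeta_i$.

To do so, fix an extension $a'$ to $V_C$, and weaken the desired clause by the literals $\neg X_{v,a'_v}$ for $v\in V_C$. The weakened clause follows from $O(1)$ available clauses on $O(1)$ variables. By implicational completeness, resolution derives it or a subclause in $O(1)$ steps. Then remove the extra literals one site at a time, by resolving with the clauses $\bigvee_bX_{v,b}$.

The same procedure for the last clause derives the empty clause. The total size is $nm^{O(1)}$.

### 6.3 Few sites reveal nothing

For a set $J$ of sites, let $\bar J$ consist of $J$ and the shares that occur in its monomial sites. Then $|\bar J|\le4|J|$. Call a partial labelling *legal* if its domain $J$ satisfies $\bar J=J$ and it satisfies every constraint whose scope lies in $J$.

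For a set $I$ of pebbling variables, let $V(I)$ consist of their shares and the monomial sites of all clauses whose variables lie in $I$. For any $J$, adding at most $3|J|$ variables to $I$ ensures $\bar J\subseteq V(I)$.

**Lemma 10.** Let $\rho$ be a legal labelling of $V(I)$ and fewer than $4k$ further sites. Let $I'\supseteq I$. Let $\zeta$ be an assignment to $I'$ that falsifies no clause and agrees on $I$ with the share sums of $\rho$. Then $\rho$ extends to a legal labelling of $\operatorname{dom}\rho\cup V(I')$ whose share sums on $I'$ are $\zeta$.

*Proof.* Each variable of $I'\setminus I$ has an unlabelled share. So we can label its remaining shares to obtain the required sum. This completes the scope of no constraint, since every labelled monomial site already has its shares labelled.

Now let $C$ be a clause whose variables lie in $I'$ but not all in $I$. The set $U$ of its unlabelled monomial sites is nonempty. The bits between $U$ and the labelled sites are forced by the equalities in (5).

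It remains to put a bit on each edge of the complete graph on $U$, with a prescribed parity at each vertex. The labelled sites already satisfy (5), so the prescribed parities sum to $F_C(s)=0$. On a connected graph, such a parity system is solvable. ∎

### 6.4 Lower bound

Let $h$ be large. Suppose there is a derivation with $S\le m^{k/2}$ and $L\le h/(12k)$. We derive a contradiction.

Fix $x$, and write $Z_g=Z_g(x)$. For a partial labelling $\rho$, let $[\rho]$ be the set of all total labellings that extend it, legal or not.

**The search.** We maintain a set $I$ of variables queried from the adversary. We also maintain a legal labelling $\rho$ of $V(I)$ whose share sums are the adversary's answers. To *open* a set $J$ of sites, make at most $3|J|$ queries so that $\bar J\subseteq V(I)$, and extend $\rho$ by Lemma 10. The search stops if an opening would take the total number of queries above $h$.

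The time interval $(t_0,t_1]$ satisfies two conditions.

- **(A)** Each $g\in M_{t_0}$ has a set $J_g$ of fewer than $k$ sites such that no $z\in[\rho]\cap Z_g$ restricts to a legal labelling of $V(I)\cup\bar J_g$.
- **(B)** Some $g\in M_{t_1}$ has $[\rho]\subseteq Z_g$.

Both hold initially, for $I=\emptyset$ and the interval $(0,2^L]$, by (Z3). Both persist when $I$ and $\rho$ grow.

Call a site *relevant* to $g$ if changing only its label can move a labelling in $[\rho]\setminus Z_g$ into $[\rho]\cap Z_g$. Relevant sites lie outside $V(I)$. Within $[\rho]$, membership in $Z_g$ depends only on the labels of the relevant sites.

At the midpoint $t$ we perform two steps.

*Step 1.* Suppose some $g\in M_t$ has at least $k$ relevant sites. Choose $k$ of them. For each chosen site $v$, take $z\in[\rho]\setminus Z_g$ that a change at $v$ moves into $Z_g$. Take a minimal partial labelling $\pi$ with
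$$\rho\subseteq\pi\subseteq z,\qquad[\pi]\cap Z_g=\emptyset.$$
Then $\pi$ labels $v$. By minimality, every site of $\operatorname{dom}\pi\setminus V(I)$ is pivotal for $(g,[\pi])$.

This gives partial labellings $\pi_1,\dots,\pi_k$. Let $W=\bigcup_j\operatorname{dom}\pi_j\setminus V(I)$, so that $|W|\ge k$. Record the *batch* $(g,\rho,\pi_1,\dots,\pi_k)$, whose *size* is $|W|$. Then open $W$. Repeat Step 1 as long as possible.

*Step 2.* Now each $g\in M_t$ has a set $J_g$ of relevant sites with $|J_g|<k$.

Suppose that, for some such $g$, a labelling $z\in[\rho]\cap Z_g$ restricts to a legal labelling $\rho'$ of $V(I)\cup\bar J_g$. Open $J_g$, applying Lemma 10 to $\rho'$ instead of $\rho$. This is allowed because $|\bar J_g|<4k$. The new $\rho$ agrees with $z$ on $J_g$, so $[\rho]\subseteq Z_g$. Set $t_1=t$.

If there are no such $g$ and $z$, then (A) holds for $M_t$. Set $t_0=t$.

**The search must run out of queries.** Suppose it reaches $t_1=t_0+1$. Let $g$ be as in (B).

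- If $g$ is an axiom, open the scope of its constraint. Every labelling in $[\rho]$ then satisfies that constraint. This contradicts (B) and (Z1).
- Otherwise, $Z_g\subseteq Z_{g'}\cup Z_{g''}$ for some $g',g''\in M_{t_0}$. This includes the case $g\in M_{t_0}$. Open $J_{g'}\cup J_{g''}$. By (A), the set $[\rho]$ then avoids both $Z_{g'}$ and $Z_{g''}$. This contradicts (B).

These last openings need at most $12k$ queries. So the search must stop by exceeding its query budget.

Let $r$ be the total size of the recorded batches. Then $3r+3kL+12k>h$. For $h\ge48k$, this gives $r>h/6$. The sets $W$ of different batches are disjoint, and all recorded lines lie in a single set $H_\tau$.

**Counting the records.** We count the possible lists of batches of total size $r$, over all $x$.

First specify $\tau$, the ordered list of at most $h$ queried variables, and the last labelling $\rho$. Since $|V(I)|=O(h)$ and $L\le h$, the number of choices is at most $(O(n))^h\le(O(n))^{6r}$. Next specify the sequence of batch sizes, in at most $2^r$ ways.

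A batch of size $w\ge k$ is then determined by:

- its line, with at most $(L+1)S\le hm^{w/2}$ choices;
- the number of queries made before it, which determines its $\rho$, with at most $h+1$ choices;
- its set $W$, with at most $\nu^w$ choices;
- the restrictions of $\pi_1,\dots,\pi_k$ to $W$, with at most $(\sigma+1)^{kw}$ choices.

The product is at most $(O(n^2\sqrt m))^w$. So there are at most $(O(n^8\sqrt m))^r$ lists of total size $r$.

Each list prescribes $r$ distinct pivotal sites, each with a fixed line and a fixed set of labellings. By (Z4), it arises for at most a fraction $(\Lambda/m)^r$ of the pointers. Here $\Lambda=O(n^2\log m)$. Every pointer produces some list, so
$$1\le\sum_{r>h/6}\left(\frac{O(n^{10}\log m)}{\sqrt m}\right)^r.$$
Since $\sqrt m=n^{10.5}$, the right side tends to 0. This is the required contradiction.

Every derivation in space $m^{k/2}$ therefore has length greater than $2^{h/(12k)-1}$. Since $N=\Theta(h^{170})$, this exceeds $2^{N^{1/200}}$ for large $h$. Lemma 7 gives both lower bounds of Theorem 6. ∎

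## 7. Scope

The lower bounds apply to monotone programs and to the two proof systems. They do not apply to general algorithms, which may use negation or algebraic cancellation. XNLP-hardness reductions need not be monotone. Transferring Theorem 1 to another problem therefore needs a monotone reduction, as in Corollaries 3 and 4. The unrestricted conjecture of Pilipczuk and Wrochna remains open.
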